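# Norms and iterated algebraic K-theory detect the stable homotopy groups of spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Witt vectors turn $\mathbb F_p$ into a ring containing $\mathbb Z$, and they are $\pi_0$ of the fixed points of Hill–Hopkins–Ravenel norms. We prove the analogous statement for the whole fixed point spectrum. Every nonzero $p$-primary element of $\pi_*\mathbb S$ survives in $(N_e^GH\mathbb F_p)^G$ once $G$ has large $p$-rank. The same holds for the torus homotopy fixed points of iterated topological Hochschild homology. It follows that every nonzero element of $\pi_*\mathbb S$ survives in some iterated algebraic K-theory spectrum $\mathrm K^{(n)}(\mathbb Z)$, and that $\mathbb S$ is a retract of $\lim_n\mathrm K^{(n)}(\mathbb Z)$. At primes large compared with $n$, the spectrum $\mathrm K^{(n)}(\mathbb Z)$ detects everything of Adams–Novikov filtration at most $n$. At every prime it detects filtration up to $n-O(\log n)$.

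## 1. Introduction

Fix a prime $p$ and put $H=H\mathbb F_p$. Write $R^{\otimes X}$ for the tensor of an $\mathbb E_\infty$-ring $R$ with a space $X$. For a compact Lie group $G$, put
$$A_G=(H^{\otimes G})^{hG}.$$
If $G$ is finite, $A_G$ receives a unital map from the fixed points $(N_e^GH)^G$ of the norm. If $G=T^d$ is a torus, $A_G$ is the homotopy fixed point spectrum of the $d$-fold iterated THH of $\mathbb F_p$. It then receives a trace map from $\mathrm K^{(d)}(\mathbb F_p)$, where $\mathrm K^{(d)}$ denotes $d$-fold iterated connective algebraic K-theory.

Read [Re] identified $\pi_0(N_e^GX)^G$, for $X$ connective, with a group of Witt vectors $W_G(\mathbb Z;\pi_0X)$. Brun, Carlsson and Dundas [BCD] found Witt vectors in the same way in $\pi_0$ of the fixed points of higher THH. The basic property of Witt vectors is that they recover $\pi_0\mathbb S=\mathbb Z$ from $\mathbb F_p$. We ask how much of the rest of $\pi_*\mathbb S$ these spectra recover, and hence how much is visible in iterated K-theory.

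A spectrum $A$ under $\mathbb S$ *detects* $x\in\pi_*\mathbb S$ if $x$ has nonzero image in $\pi_*A$.

### Previous results

* Quillen [Q2] showed that $\mathrm K(\mathbb Z)$ detects the image of $J$ in degrees $4k-1$. Mitchell [Mi] showed that it has no periodicity beyond height one.
* Angelini-Knoll [AK] conjectured that if $R$ detects the $n$-th Greek letter family, then $\mathrm K(R)$ detects the next one. This predicts that the $n$-th family is detected in $\mathrm K^{(n)}(\mathbb Z)$, and in $\mathrm K^{(n)}(\mathbb F_\ell)$ when $\ell$ generates $(\mathbb Z/p^2)^\times$. For $n=2$ and $p\ge5$ he proved that both spectra detect $\beta_k$ when $p\nmid k$. He raised the problem of detecting the divided $\beta$-family.
* The chromatic heights are known. The spectrum $\mathrm K^{(n)}(\mathbb Z)$ has height $n$ [BSY, CMNN]. Following [CDD, Ro, V], Zha [Z1, Z2] recently proved that $A_{T^d}$ has height $d-1$. Height alone does not imply detection, since an even ring of any height can kill all positive stems.
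* Norms of Real bordism to cyclic $2$-groups detect the Kervaire classes and certain other families [HHR, LSWX]. Hill [Hi] showed that none of them detects $\eta^3$.

### New results

We say that $x$ has *filtration at most $s$* if it does not lie in filtration $s+1$. Such an $x$ is nonzero. Adams–Novikov filtration is taken after localizing at $p$. Put
$$C(d)=2d^3(d+1)+2.$$

**Theorem A.**

1. For $j\geq1$ and $n>j+\log_2j$, the map $\pi_j\mathbb S\to\pi_j\mathrm K^{(n)}(\mathbb Z)$ is injective.
2. For each $m$, the map $\tau_{\le m}\mathbb S\to\tau_{\le m}\mathrm K^{(n)}(\mathbb Z)$ has a retraction for all large $n$. The unit $\mathbb S\to\lim_n\mathrm K^{(n)}(\mathbb Z)$ also has a retraction. Here the tower is induced by the rank map $\mathrm K(\mathbb Z)\to\mathbb Z$.
3. If $p^{\,n+1-s}\ge C(n+1)$, then $\mathrm K^{(n)}(\mathbb Z)$ detects every element of Adams–Novikov filtration at most $s$. In particular, if $p\ge C(n+1)$, it detects every element of filtration at most $n$.
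4. Parts 1 and 3 also hold with $\mathrm K^{(n+1)}(R)$ in place of $\mathrm K^{(n)}(\mathbb Z)$, for any nonzero connective $\mathbb E_\infty$-ring $R$. Part 3 also holds for $\mathrm K^{(n)}(\mathbb F_\ell)$, if $n\ge1$, $p$ is odd and $\ell$ generates $(\mathbb Z/p^2)^\times$.

For $p\ge C(n+1)$, sparseness shows that no Adams–Novikov differential hits the $n$-line. So $\mathrm K^{(n)}(\mathbb Z)$ and $\mathrm K^{(n)}(\mathbb F_\ell)$ detect every homotopy class represented by a nonzero class on that line. This proves Angelini-Knoll's prediction at every height, for large primes, and it includes the divided families. For example, $\mathrm K^{(2)}(\mathbb Z)$ detects all existing $\beta_{i/j,k}$ when $p\ge218$, and $\mathrm K^{(3)}(\mathbb Z)$ detects the $\gamma$-family when $p\ge642$.

Theorem A follows from two results about $A_G$.

**Theorem B.** Let $G$ be a compact Lie group containing $(\mathbb Z/p)^d$.

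1. If $x\in\pi_j\mathbb S$ has mod $p$ Adams filtration at most $s$, where $s<d$ and $j+s<p^{d-s}$, then $A_G$ detects $x$.
2. Let $P$ be a spectrum such that $\bigoplus_i\pi_iP$ is a finite $p$-group. If $d$ is large enough in terms of $P$, every map $\mathbb S\to P$ extends over $A_G$.

**Theorem C.** If $s\geq 0$ and $p^{d-s}\ge C(d)$, then $A_{T^d}$ detects every element of Adams–Novikov filtration at most $s$.

For finite $G$, Theorem B passes to $(N_e^GX)^G$ whenever the unit of $H$ factors as $\mathbb S\to X\to H$. At $p=2$ it also passes to the fixed points of $N_{C_2}^{C_2\times V}MU_{\mathbb R}$ with $V=(\mathbb Z/2)^d$, since this spectrum restricts to $N_e^VMU$. Thus Hill's obstruction disappears for groups of large rank.

The bound $n$ in Theorem A(3) is the natural one. Since $\mathrm K^{(n)}(\mathbb Z)$ is $T(n+1)$-acyclic [CMNN], it kills the Greek letter elements built from high powers of a $v_{n+1}$-self map. For $n\le2$ and $p\ge7$, the standard such elements have filtration exactly $n+1$ [MRW]. We do not prove the sharp bound at small primes, and we do not treat Angelini-Knoll's conjecture for arbitrary $R$.

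### Method

We never compute $\pi_*A_G$. After truncating the Adams spectral sequence, $X\mapsto H^{\otimes X}$ becomes a polynomial functor. Consequently an element that dies in $A_G$ comes from an explicit finite $G$-complex with small isotropy groups (§3). The equivariant cohomology of this complex is supported in high codimension, which forces the element into high filtration (§§4–5). For complex cobordism the codimension bound holds only up to a loss in the truncation. In §6 we bound this loss by a Newton polygon argument.

Some familiar ideas enter. Polynomial functors are determined on small finite sets, as in Goodwillie calculus. Lemma 4.3 is the usual localization argument of Atiyah–Segal and Quillen. Codimension produces filtration as it does in the Hopkins–Ravenel chromatic convergence theorem.

## 2. Truncated Adams towers

Let $E$ be a commutative algebra in a stable symmetric monoidal $\infty$-category, and let $I$ be the fibre of its unit. Put
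$$L_r(E)=\lim_{\emptyset\ne U\subseteq\{1,\dots,r\}}E^{\otimes U}.$$
The fibre of $\mathbf 1\to L_r(E)$ is $I^{\otimes r}$. So an element of $\pi_*\mathbb S$ has $E$-Adams filtration at least $r$ exactly when it vanishes in $L_r(E)$.

We use Pstrągowski's category $\mathrm{Syn}$ of $H$-synthetic spectra, with its functor $\nu:\mathrm{Sp}\to\mathrm{Syn}$. Put $S^{j,u}=\Sigma^{j-u}\nu S^u$. We call $j$ the *stem* and $u$ the *weight*. We need the following facts [P, §4], [BHS, §9].

* The functor $\nu$ is symmetric monoidal. It preserves sums, and it preserves cofibre sequences that are short exact on mod $p$ homology. The $S^{j,u}$ are compact and invertible.
* There is a class $\lambda\in\pi_{0,-1}\mathbf 1$ such that
$$\pi_{j,u}(\nu X/\lambda)=\operatorname{Ext}^{u-j,u}_{\mathcal A_*}(\mathbb F_p,H_*X).$$
The objects $\mathbf 1/\lambda^w$ form a tower of commutative algebras.
* Inverting $\lambda$ is a symmetric monoidal localization onto $\mathrm{Sp}$ that sends $\nu X$ to $X$. The $\lambda$-Bockstein spectral sequence of $\nu X$ is the Adams spectral sequence of $X$.

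Let $\Gamma=\operatorname{map}(\mathbf 1,-)$. If $X$ is connective, then $\nu X/\lambda$ has no homotopy in negative weights, so $\Gamma\nu X\simeq X$. For $w\ge1$ we obtain a natural lax symmetric monoidal map
$$X\longrightarrow Q_wX:=\Gamma(\nu X/\lambda^w).$$
The spectrum $Q_wX$ has a finite filtration whose layers have homotopy groups $\operatorname{Ext}^{*,u}$, for $0\le u<w$. This has three consequences.

* $Q_wX=0$ if $X$ is $w$-connective.
* $Q_wX=\tau_{<w}X$ if $X$ is an $H$-module.
* $\bigoplus_i\pi_iQ_wX$ is finite if $X$ has finite type.

For $E=H$ or $MU$, put
$$L_{r,w}(E)=\Gamma(L_r(\nu E)/\lambda^w)=\lim_UQ_w(E^{\otimes U}).$$
Write $\bar E$ for the cofibre of $\mathbb S\to E$. It is $1$-connective, and $\nu\bar E$ is the cofibre of $\mathbf 1\to\nu E$.

**Lemma 2.1.**

1. The map $Q_w\mathbb S\to L_{r,w}(H)$ is an equivalence for $r\ge w$.
2. The fibre of $L_r(H)\to L_{r,w}(H)$ is $(w-r+1)$-connective.
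3. $\pi_jL_r(MU)\otimes\mathbb Z_p\cong\lim_w\pi_jL_{r,w}(MU)$.

*Proof.* For connective $X$, the map
$$Q_wX\to\lim_UQ_w(H^{\otimes U}\otimes X)=\lim_U\tau_{<w}(H^{\otimes U}\otimes X)$$
has fibre $\Sigma^{-r}Q_w(\bar H^{\otimes r}\otimes X)$. This vanishes for $r\ge w$, which proves part 1.

Taking the limit over $r$ and $w$ gives $\lim_wQ_wX\simeq\lim_r(L_r(H)\otimes X)\simeq X^\wedge_p$. Apply this to $X=MU^{\otimes U}$. The groups $\pi_jL_{r,w}(MU)$ are finite, so there is no $\lim^1$ term, and part 3 follows.

The fibre in part 2 is a limit of $w$-connective spectra over a poset of dimension $r-1$. ∎

We also use a standard fact about phantom maps.

**Lemma 2.2.** Suppose that every $\pi_iP$ is finite. Let $f:W\to P$ be a map such that $\pi_*(f\otimes Y)=0$ for all finite spectra $Y$. Then $f$ is null.

*Proof.* The spectrum $P$ is the Brown–Comenetz dual of its own dual $P^\vee$. So $f$ is determined by the composite $\pi_0(W\otimes P^\vee)\to\pi_0(P\otimes P^\vee)\to\mathbb Q/\mathbb Z$. This vanishes because $P^\vee$ is a filtered colimit of finite spectra. ∎

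## 3. Barycentre spaces

For a finite CW complex $X$, let $B_n(X)$ be the space of probability measures on $X$ supported on at most $n$ points. This is the classical barycentre space, and $B_n(\emptyset)=\emptyset$. The construction is a topologically enriched functor, so it defines a functor on the $\infty$-category of finite spaces. Put
$$Z_n(X)=\operatorname{cofib}\big(\Sigma^\infty_+B_n(X)\to\mathbb S\big).$$

**Proposition 3.1.** Let $w=n+1$. There is a natural transformation of functors on finite spaces
$$H^{\otimes X}\longrightarrow Z_n(X)\otimes Q_w\mathbb S$$
whose value at $X=\emptyset$ is the canonical map $\mathbb S\to Q_w\mathbb S$.

*Proof.* The functor $X\mapsto H^{\otimes X}$ from spaces to spectra preserves sifted colimits, so it is left Kan extended from the category $\mathrm{Fin}$ of finite sets. It therefore suffices to construct the transformation on $\mathrm{Fin}$. We will factor it through $\Phi(U)=Q_w(H^{\otimes U})$.

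We claim that $\Phi$ is left Kan extended from $\mathrm{Fin}_{\le n}$. Let $|U|=m>n$. The cube $U'\mapsto\Phi(U')$, indexed by the subsets of $U$, has total cofibre $Q_w(\bar H^{\otimes m})=0$. Hence
$$\Phi(U)=\operatorname*{colim}_{U'\subsetneq U}\Phi(U').$$
The proper subsets of $U$ are cofinal in $(\mathrm{Fin}_{\le m-1})_{/U}$, because taking images is left adjoint to their inclusion. Thus the restriction of $\Phi$ to $\mathrm{Fin}_{\le m}$ is left Kan extended from $\mathrm{Fin}_{\le m-1}$. The claim follows by induction.

Now put $\Psi(U)=Z_n(U)\otimes Q_w\mathbb S$. If $1\le|U|\le n$, then $B_n(U)$ is a simplex, so $\Psi(U)=0$. No nonempty set maps to $\emptyset$, so the restriction of $\Psi$ to $\mathrm{Fin}_{\le n}$ is right Kan extended from $\{\emptyset\}$. Therefore
$$\operatorname{Nat}_{\mathrm{Fin}}(\Phi,\Psi)\simeq\operatorname{Nat}_{\mathrm{Fin}_{\le n}}(\Phi,\Psi)\simeq\operatorname{Map}(Q_w\mathbb S,Q_w\mathbb S).$$
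Take the transformation corresponding to the identity. ∎

Let $X$ be a compact Lie group and $G\subseteq X$ a closed subgroup. Put $B=B_{w-1}(X)$ and $Q=Q_w\mathbb S$. By naturality, the map of Proposition 3.1 is $G$-equivariant. We obtain a commutative diagram whose bottom row is a cofibre sequence:
$$
\begin{array}{ccccc}
&&\mathbb S&\longrightarrow&A_X\\
&&\downarrow&&\downarrow\\
(B_+\otimes Q)^{hG}&\longrightarrow&Q^{hG}&\longrightarrow&(Z_{w-1}(X)\otimes Q)^{hG}.
\end{array}\tag{3.1}
$$

**Lemma 3.2.** The space $B_n(X)$ is a finite $G$-CW complex whose isotropy groups have order at most $n$. If $G=X=T^d$, then every cell $G/K\times D^a$ satisfies
$$(a+1)\,|K|\le(d+1)n.$$

*Proof.* We may assume $n\geq1$. Realize $X$ as a real algebraic group of matrices. The polynomial functions on $X$ of degree at most $2n$ form a finite-dimensional representation $W$, and they take arbitrary values on any $2n$ points. So integration embeds $B_n(X)$ equivariantly in $W^*$.

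The image is a polynomial image of $X^n\times\Delta^{n-1}$, so it is compact and semialgebraic. A compact invariant semialgebraic subset of a representation of a compact Lie group is a finite equivariant CW complex [PS].

If $K$ fixes a measure, then the support of that measure is a nonempty union of free $K$-orbits. Hence $|K|\le n$.

In the torus case, put $m=\lfloor n/|K|\rfloor$. The $K$-fixed set is a semialgebraic image of $(T^d)^m\times\Delta^{m-1}$, so it has dimension at most $(d+1)m-1$. It contains every cell of type $G/K$. ∎

## 4. From codimension to filtration

Fix $w\ge1$, a compact abelian Lie group $G$, and $E\in\{H,MU\}$. We work in
$$\mathcal C=\operatorname{Fun}\big(BG,\operatorname{Mod}_{\mathbf 1/\lambda^w}(\mathrm{Syn})\big).$$
Spectra and $G$-spaces give objects of $\mathcal C$ by tensoring with its unit $\mathbb 1$. Let $\mathcal E=\nu E/\lambda^w$, with trivial action. Write
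$$\pi_{j,u}N=\pi_j\big(\operatorname{map}(S^{0,u},N)^{hG}\big),\qquad \mathcal E_\star N=\pi_\star(\mathcal E\otimes N),\qquad S=\pi_\star\mathcal E,$$
where $\star$ denotes the bigrading. For a finite $G$-CW complex $B$, put
$$\mathfrak a(B)=\ker\big(S\to\pi_\star\mathcal E^{B_+}\big).$$

Let $g=(g_1,\dots,g_m)$ be a sequence of homogeneous elements of $S$ of even stem. We say that $g$ has *grade at least $r$* if the Koszul cohomology $H^k(g;S)$ vanishes for $k<r$.

**Proposition 4.1.** Suppose that $g$ has grade at least $r$ and that $\lambda^\mu g_i\in\mathfrak a(B)$ for all $i$. Let $Y=\mathbb S$, or, if $E=H$, let $Y$ be any finite spectrum. Then $\lambda^{r\mu}$ annihilates the image of
$$\pi_\star(B_+\otimes Y)\longrightarrow\pi_\star Y\longrightarrow\pi_\star(L_r(\mathcal E)\otimes Y).$$

*Proof.* Call $N\in\mathcal C$ *bounded* if $\operatorname{map}(S^{0,u},\mathcal E\otimes N)=0$ for $u\ll0$. Call $M$ *free* if the $\mathcal E$-module $\mathcal E\otimes M$ is a sum of objects $\Sigma^{j,u}\mathcal E$, with only finitely many summands of weight below any given bound.

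Free objects are closed under shifts, finite sums and tensor products. The objects $\mathcal E$ and $\mathcal I=\operatorname{fib}(\mathbb 1\to\mathcal E)$ are free, because $E\otimes E$ and $E\otimes\bar E$ are free $E$-modules of finite type. The object $Y$ is also free: $\mathcal E$ is an algebra over $\Gamma\nu E=E$, and $E\otimes Y$ is a finite free $E$-module.

If $M$ is free and $N$ is bounded, then $M\otimes N$ is bounded, and
$$\mathcal E_\star(M\otimes N)\text{ is a sum of shifts of }\mathcal E_\star N,\text{ naturally in }N.\tag{4.1}$$
Indeed, the relevant sum is finite in each weight, so it commutes with homotopy fixed points.

*Step 1: a lift.* Regard $g$ as a map $\mathbb 1\to M$, where $M=\bigoplus_i\Sigma^{-|g_i|}\mathcal E$. Let $J$ be its fibre, and let $\epsilon:B_+\to\mathbb 1$ be the augmentation. By hypothesis, $\lambda^\mu\epsilon$ lifts to $J$. Using the diagonal $B\to B^r$, we see that $\lambda^{r\mu}\epsilon$ lifts to $J^{\otimes r}$.

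*Step 2: the map $\mathcal E_\star J^{\otimes(i+1)}\to\mathcal E_\star J^{\otimes i}$ is zero for $i<r$.* Consider the fibre sequences
$$J^{\otimes(i+1)}\to J^{\otimes i}\to M\otimes J^{\otimes i}.$$
They show that each $J^{\otimes i}$ is bounded. Put $D_i=\mathcal E_\star J^{\otimes i}$. We prove by induction that $H^k(g;D_i)=0$ for $k<r-i$. For $i=0$ this is the hypothesis.

Suppose it holds for some $i<r$. Then $H^0(g;D_i)=0$, so the map $(g_1,\dots,g_m):D_i\to D_i^{\oplus m}$ is injective. Using the multiplication of $\mathcal E$, this map factors through $D_i\to\mathcal E_\star(M\otimes J^{\otimes i})$. The latter map is therefore injective as well. Hence $D_{i+1}\to D_i$ is zero, and there is an exact sequence of $S$-modules
$$0\to D_i\to\mathcal E_\star(M\otimes J^{\otimes i})\to\Sigma D_{i+1}\to0.$$
By (4.1), the middle term is a sum of shifts of $D_i$. The long exact sequence in Koszul cohomology gives $H^k(g;D_{i+1})=0$ for $k<r-i-1$.

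*Step 3: replacing $J$ by $\mathcal I$.* Let $y\in\pi_\star Y$ come from $\pi_\star(B_+\otimes Y)$. By Step 1, $\lambda^{r\mu}y$ lifts to $J^{\otimes r}\otimes Y$.

Suppose that it lifts to $\mathcal I^{\otimes k}\otimes J^{\otimes(r-k)}\otimes Y$ for some $k<r$. By Step 2 and (4.1), the image of this lift in $\mathcal I^{\otimes k}\otimes J^{\otimes(r-k-1)}\otimes Y$ is zero in $\mathcal E_\star$. So that image lifts to $\mathcal I^{\otimes(k+1)}\otimes J^{\otimes(r-k-1)}\otimes Y$.

After $r$ steps, $\lambda^{r\mu}y$ lifts to $\mathcal I^{\otimes r}\otimes Y$, which is the fibre of $Y\to L_r(\mathcal E)\otimes Y$. ∎

**Corollary 4.2.** Let $X$ be a compact Lie group containing $G$. Suppose that the hypothesis of Proposition 4.1 holds for $B=B_{w-1}(X)$, and that $r\mu<w$. If $x\in\pi_j\mathbb S$ vanishes in $A_X$, then it vanishes in $L_{r,w-r\mu}(E)$.

*Proof.* By (3.1), the image of $x$ in $\pi_{j,0}\mathbb 1$ comes from $\pi_{j,0}(B_+\otimes\mathbb 1)$. Apply Proposition 4.1 and forget the $G$-action. In the homotopy of $L_r(\nu E)$ we obtain $\lambda^{r\mu}x=\lambda^wy$ for some $y$.

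The object $L_r(\nu E)/\lambda$ has no homotopy in negative weights. So multiplication by $\lambda$ is injective in weights $\le0$, and $x=\lambda^{w-r\mu}y$. ∎

The ring map $E\to Q_wE$ gives each character $\chi$ of $G$ an Euler class $t_\chi\in S$ of bidegree $(-2,0)$. For $K\subseteq G$, let $K^\perp$ be the group of characters trivial on $K$. Put $I_K=(t_\chi:\chi\in K^\perp)$. We use the same notation for the ideal with these generators in other rings containing the $t_\chi$.

**Lemma 4.3.** Let $\mathcal K_a$ be the set of isotropy groups of the equivariant $a$-cells of $B$. Then
$$\prod_a\ \bigcap_{K\in\mathcal K_a}I_K\ \subseteq\ \mathfrak a(B).$$

*Proof.* A character in $K^\perp$ defines an equivariantly trivial line bundle on $G/K$. So $I_K$ annihilates the $S$-algebra $\pi_\star\mathcal E^{G/K_+}$. The $a$-th factor of the product therefore annihilates the cohomology of the $a$-th skeletal quotient of $B$. By induction over the skeleta, the product annihilates $\pi_\star\mathcal E^{B_+}$. ∎

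## 5. Proof of Theorem B

Write $X$ for the group in the theorem. We apply §4 to $E=H$, the subgroup $V=(\mathbb Z/p)^d$, and $B=B_{w-1}(X)$. In this case
$$S=\mathbb F_p[\lambda]/\lambda^w\otimes H^*(BV).$$
This ring is free over the polynomial ring $S_0=\mathbb F_p[t_1,\dots,t_d]$ on the Euler classes of a basis of characters.

The ideal $I_K\subseteq S_0$ is generated by $d-\operatorname{rank}K$ independent linear forms. Every isotropy group of $B$ has order less than $w$. So if
$$w\le p^{\,d-r+1},\tag{5.1}$$
then $I_K$ has height at least $r$ for each isotropy group $K$.

The ideal of Lemma 4.3, formed in $S_0$, then lies in no prime of height less than $r$. Since $S_0$ is Cohen–Macaulay and $S$ is flat over it, homogeneous generators of this ideal have grade at least $r$. Thus (5.1) gives the hypothesis of Proposition 4.1 with $\mu=0$.

*Part 1.* Take $r=s+1$ and $w=j+s+1$. These satisfy (5.1). If $x$ vanishes in $A_X$, then it vanishes in $L_{r,w}(H)$ by Corollary 4.2. By Lemma 2.1(2), the map $\pi_jL_r(H)\to\pi_jL_{r,w}(H)$ is injective. So $x$ has Adams filtration at least $s+1$.

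*Part 2.* The spectrum $P$ is an iterated extension of $k$ shifts of $H$, for some $k$. The maps in the Adams tower are zero on mod $p$ cohomology, so any map $\mathbb S\to P$ extends over $L_k(H)$. Since $P$ is bounded above, Lemma 2.1(2) extends it over $L_{k,w}(H)$ for some $w$ depending only on $P$. In particular it extends over $Q=Q_w\mathbb S$.

It remains to extend $\mathbb S\to Q$ over $A_X$. Let $d$ be large enough that (5.1) holds with $r=w$. Apply Proposition 4.1 in weight zero, together with Lemma 2.1(1). We find that
$$(B_+\otimes Q)^{hV}\to Q^{hV}\to Q$$
is zero on homotopy after tensoring with any finite spectrum. By Lemma 2.2 it is null.

So $Q^{hV}\to Q$ extends over $(Z_{w-1}(X)\otimes Q)^{hV}$. Composing with the right vertical map of (3.1) gives the required extension. ∎

## 6. Proof of Theorem C

We now take $E=MU$ and $G=X=T^d$. Put $c=d-s$, so that $c\geq1$. Assume $w\ge p^s$.

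### 6.1 The coefficient ring

Write $\pi_*MU_{(p)}=\mathbb Z_{(p)}[x_1,x_2,\dots]$ with $|x_i|=2i$. Choose $x_{p^h-1}$ to be the coefficient of $t^{p^h}$ in the $p$-series $[p](t)$, and put $x_0=p$. Every coefficient of $[p](t)$ lies in the ideal $(x_{p^h-1}:h\ge0)$.

The Adams spectral sequence of $MU$ collapses, and its $E_2$-term is $\mathbb F_p[a_0,a_1,\dots]$, where $a_i$ detects $x_i$. The class $a_i$ has filtration $1$ if $i+1$ is a power of $p$, and filtration $0$ otherwise [Ra, §3.1]. Its weight $u_i$ is accordingly $2i+1$ or $2i$. Hence
$$S=\mathbb Z_p[\lambda,a_0,a_1,\dots][t_1,\dots,t_d]/(\lambda a_0-p,\ \lambda^w),\qquad x_i\mapsto\lambda^{u_i}a_i.$$
Only polynomials in the Euler classes $t_i$ occur, because $\nu MU/\lambda^w$ has only finitely many nonzero stems in each weight.

We use the auxiliary noetherian ring
$$\mathcal R=\mathbb Z_p[a_0,\dots,a_w,t_1,\dots,t_d][[\lambda]]/(\lambda a_0-p).$$
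It is $\lambda$-adically complete, and $\lambda$ is a nonzerodivisor in it. The quotient $\mathcal R/\lambda=\mathbb F_p[a_0,\dots,a_w,t_1,\dots,t_d]$ is regular. So $\mathcal R_{\mathfrak q}$ is regular for every prime $\mathfrak q$ containing $\lambda$. The ring $S_0=\mathcal R/\lambda^w$ is bigraded and Cohen–Macaulay, and $S$ is a polynomial algebra over it.

Define a formal group law $F$ over $\mathcal R$ by sending $x_i$ to $\lambda^{u_i}a_i$ for $i\le w$, and to $0$ for $i>w$. Modulo $\lambda^w$ this is the formal group law of $S$.

The coefficients of $F$ in total degree $m$ are divisible by $\lambda^{2m-2}$, and so are those of its inverse series. Thus these series converge at all elements of $\mathcal R$, and $F$ is additive modulo $\lambda$. Writing $[p](t)=\sum_mb_mt^m$, we have
$$\lambda^{2m-1}\mid b_m\ \text{ for all }m,\qquad b_{p^h}=\lambda^{2p^h-1}a_{p^h-1}\ \text{ for }h\le s.\tag{6.1}$$

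Let $\Lambda=\mathbb Z^d$ be the character group of $T^d$. The Euler classes lift to $\mathcal R$ as
$$t_\chi=[\chi_1](t_1)+_F\dots+_F[\chi_d](t_d).$$
For finite $K$, the ideal $I_K\subseteq\mathcal R$ has $d$ generators, given by a basis of $K^\perp$.

### 6.2 The estimate for one orbit

For real $y$, define a nondecreasing integer-valued function
$$\theta(y)=2\sum_{\substack{k\ge1,\ 0\le i\le sk\\ p^{ck+i}\le y}}p^{\,i}.$$

**Proposition 6.1.** Let $K\subseteq T^d$ be finite. Let $\mathfrak q$ be a prime of $\mathcal R$ containing $\lambda$, such that $\mathfrak q/\lambda$ has height at most $s$. Then
$$\lambda^{d\,\theta(|K|)}\in I_K\mathcal R_{\mathfrak q}.$$

*Proof.* We use two results from commutative algebra [HS, §6.8 and §13.3].

* *The valuative criterion.* An element of a noetherian local domain lies in the integral closure $\overline I$ of an ideal $I$ if it lies in $IO$ for every discrete valuation ring $O$ dominating the domain.
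* *The Briançon–Skoda theorem of Lipman and Sathaye.* If an ideal $I$ of a regular ring has $d$ generators, then $(\overline I)^d\subseteq\overline{I^d}\subseteq I$.

So let $O$ be a discrete valuation ring dominating $\mathcal R_{\mathfrak q}$. We may assume that it is complete. Normalize its valuation $v$ by $v(\lambda)=1$. It suffices to prove
$$\min_{\chi\in K^\perp}v(t_\chi)\le\theta(|K|).\tag{6.2}$$

*The valuation filtration.* The law $F$ makes $O$ a group, and $\chi\mapsto t_\chi$ is a homomorphism $\Lambda\to O$. For $\rho\ge0$ in the value group, the ideals $O_{\ge\rho}$ and $O_{>\rho}$ are subgroups. Choose an element $z_\rho$ of valuation $\rho$. The rescaled law $z_\rho^{-1}F(z_\rho y,z_\rho y')$ reduces to the additive law. This identifies $O_{\ge\rho}/O_{>\rho}$ with the additive group of the residue field.

Let $\Lambda_{\ge\rho}$ and $\Lambda_{>\rho}$ be the preimages of these subgroups in $\Lambda$. Their quotient embeds in the residue field, so it is an $\mathbb F_p$-vector space of dimension at most $d$.

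*Multiplication by $p$.* Put
$$\phi(\rho)=\min_m\big(v(b_m)+m\rho\big),$$
so that $\phi(\rho)\geq\rho+1$ by (6.1). Let $m^{\min}(\rho)$ and $m^{\max}(\rho)$ be the smallest and largest $m$ attaining this minimum. For $\rho<\rho'$ we have
$$m^{\max}(\rho')\le m^{\min}(\rho),\qquad\phi(\rho')-\phi(\rho)\le m^{\min}(\rho)(\rho'-\rho).\tag{6.3}$$

The series $[p]$ induces a map $O_{\ge\rho}/O_{>\rho}\to O_{\ge\phi(\rho)}/O_{>\phi(\rho)}$. It is given by the reduction of $z_{\phi(\rho)}^{-1}[p](z_\rho y)$. This reduction is a homomorphism of additive formal group laws, and hence an additive polynomial. Its lowest and highest degrees are $m^{\min}(\rho)$ and $m^{\max}(\rho)$. So its kernel has order at most $m^{\max}(\rho)/m^{\min}(\rho)$.

*The starting point.* Let $h$ be least with $a_{p^h-1}\notin\mathfrak q$. Since $\mathfrak q/\lambda$ has height at most $s$, we have $h\le s$. For the same reason, the $\mathbb F_p$-linear forms in $t_1,\dots,t_d$ that lie in $\mathfrak q/\lambda$ form a space of dimension at most $s-h$. Hence
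$$[\Lambda:\Lambda_{>0}]\ge p^{\,d-s+h}=p^{\,c+h}.$$
By (6.1), $v(b_{p^h})=2p^h-1<v(b_m)$ for all $m>p^h$. Therefore $\phi(0)<2p^h$ and $m^{\max}(0)\le p^h$.

*Iteration.* Define
$$\rho_0=0,\qquad\rho_{k+1}=\phi(\rho_k),\qquad m_0=p^h,\qquad m_{k+1}=m^{\min}(\rho_k),$$
and put $N_k=[\Lambda_{\ge\rho_k}:\Lambda_{>\rho_k}]$. By (6.3) and the starting point, $m^{\max}(\rho_k)\le m_k$ for all $k$.

Multiplication by $p$ maps $\Lambda_{\ge\rho_k}/\Lambda_{>\rho_k}$ to $\Lambda_{\ge\rho_{k+1}}/\Lambda_{>\rho_{k+1}}$, with kernel of order at most $m_k/m_{k+1}$. So the ratio $N_k/m_k$ is nondecreasing in $k$. Since $N_0/m_0\ge p^c$, we get
$$p^cm_k\le N_k\le p^d.$$
We may therefore write $N_0\cdots N_{k-1}=p^{ck+i_k}$ with $0\le i_k\le sk$.

By (6.3), $\rho_{k+1}-\rho_k\le m_k(\rho_k-\rho_{k-1})$ for $k\ge1$. Also $\rho_1<2m_0$. It follows that
$$\rho_k-\rho_{k-1}\le2m_0\cdots m_{k-1}\le2p^{i_k}.\tag{6.4}$$

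*Conclusion.* Let $\rho$ be the left side of (6.2). If $\rho>\rho_{k-1}$, then $K^\perp\subseteq\Lambda_{>\rho_{k-1}}$, and so
$$|K|=[\Lambda:K^\perp]\ge N_0\cdots N_{k-1}=p^{ck+i_k}.$$
Thus the $k\geq1$ with $\rho>\rho_{k-1}$ form a finite initial segment, and for each of them the pair $(k,i_k)$ occurs in the sum defining $\theta(|K|)$. Summing (6.4) over these $k$ gives $\rho\le\theta(|K|)$. ∎

### 6.3 Summing over the cells

Let $B=B_{w-1}(T^d)$ and $D=(d+1)w$. Put
$$\mu=d\sum_{a\ge0}\theta\Big(\frac D{a+1}\Big).$$
Let $\mathfrak a_0$ be the ideal of Lemma 4.3, formed in $S_0$. By Lemma 3.2, every $K\in\mathcal K_a$ has order at most $D/(a+1)$. Localization commutes with finite products and finite intersections of ideals. So Proposition 6.1 shows that $\lambda^\mu$ lies in $\mathfrak a_0$ after localizing at any prime of $S_0$ of height at most $s$.

The bihomogeneous ideal $(\mathfrak a_0:\lambda^\mu)$ is therefore contained in no such prime. Let $g$ be a finite homogeneous generating set for it. Since $S_0$ is Cohen–Macaulay and $S$ is flat over $S_0$, the sequence $g$ has grade at least $s+1$. By Lemma 4.3, $\lambda^\mu g_i\in\mathfrak a(B)$ for all $i$. So the hypothesis of Proposition 4.1 holds with $r=s+1$.

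It remains to compare $r\mu$ with $w$. Put $q=p^c$. Using $sk+1\le dk$, we find
$$\sum_{a\ge0}\theta\Big(\frac D{a+1}\Big)=2\sum_{k\ge1}\sum_{i=0}^{sk}p^i\Big\lfloor\frac D{p^{ck+i}}\Big\rfloor\le2D\sum_{k\ge1}\frac{sk+1}{q^k}\le\frac{2Dd}{q-2+q^{-1}}.$$
Since $r\le d$, this gives
$$r\mu\le\delta w,\qquad\text{where}\quad\delta=\frac{2d^3(d+1)}{q-2+q^{-1}}.$$
The number $\delta$ is independent of $w$, and the hypothesis $q\ge C(d)$ gives $\delta<1$.

Suppose now that $x\in\pi_j\mathbb S$ vanishes in $A_{T^d}$. By Corollary 4.2 it vanishes in $L_{r,w'}(MU)$, where $w'=w-r\mu\ge(1-\delta)w$. Letting $w\to\infty$, Lemma 2.1(3) shows that $x$ vanishes in $\pi_jL_r(MU)\otimes\mathbb Z_p$. It therefore vanishes in $\pi_jL_r(MU)_{(p)}$. So $x$ has Adams–Novikov filtration at least $s+1$. ∎

## 7. Proof of Theorem A

**Trace maps.** The construction is standard; see [F, Z2]. An $\mathbb E_\infty$-map $R\to A_{T^d}$ is the same as a $T^d$-equivariant map $R\to H^{\otimes T^d}$, with trivial action on $R$. Applying THH gives a $T^{d+1}$-equivariant map $\mathrm{THH}(R)\to H^{\otimes T^{d+1}}$. Composing with the multiplicative trace $\mathrm K(R)\to\mathrm{THH}(R)^{hS^1}$ [BGT] gives an $\mathbb E_\infty$-map $\mathrm K(R)\to A_{T^{d+1}}$.

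Each $A_G$ is $p$-complete, and $\mathrm K(\mathbb F_p)^\wedge_p\simeq\mathbb Z_p$ [Q1]. So the trace for $\mathbb F_p$ gives a map $\mathbb Z\to A_{T^1}$. By iteration we obtain, for every prime $p$, maps of $\mathbb E_\infty$-rings
$$\mathrm K^{(n)}(\mathbb Z)\longrightarrow A_{T^{n+1}}.\tag{7.1}$$

**Part 1.** Let $x\in\pi_j\mathbb S$ be nonzero, and choose $p$ such that its $p$-primary component is nonzero. By Adams's vanishing line [Ra, §3.4], $x$ has mod $p$ Adams filtration at most $j$. The hypothesis gives $p^{n+1-j}>2j$. Apply Theorem B(1) with $d=n+1$ and $s=j$, and use (7.1).

**Part 2.** Write $R_n=\mathrm K^{(n)}(\mathbb Z)$. This spectrum is connective. It has $\pi_0R_n=\mathbb Z$, since $\mathrm K_0$ of a connective ring depends only on its $\pi_0$.

Let $\kappa:\mathbb Z\to\Sigma\tau_{[1,m]}\mathbb S$ be the map with fibre $\tau_{\le m}\mathbb S$. It has finite order, say $M$, so it extends over $\mathbb Z/M$. Let $P$ be the fibre of such an extension. Then $\pi_0P=\mathbb Z/M$, and $\bigoplus_i\pi_iP$ is finite.

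Apply Theorem B(2) and (7.1) to each primary summand of $P$. For large $n$, the class $1\in\pi_0P$ extends to a map $R_n\to P$. The composite $R_n\to P\to\mathbb Z/M$ is the canonical map, since it is determined by its effect on $\pi_0$. Hence $\kappa$ vanishes on $R_n$, and $R_n\to\mathbb Z$ lifts to a map $R_n\to\tau_{\le m}\mathbb S$. This lift sends $1$ to $1$, so it restricts to the truncation map on $\mathbb S$. This proves the first assertion.

For the second, let $W$ be the fibre of $\mathbb S\to\lim_nR_n$. It is also the fibre of $\tau_{>0}\mathbb S\to\lim_n\tau_{>0}R_n$. By the first assertion, the map $W\to\tau_{>0}\mathbb S$ becomes null in $\tau_{[1,m]}\mathbb S$ for every $m$. It is therefore zero on homotopy after tensoring with any finite spectrum, and by Lemma 2.2 it is null. So $W\to\mathbb S$ is null, and $\mathbb S\to\lim_nR_n$ has a retraction.

**Part 3.** Combine Theorem C with (7.1).

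**Part 4.** A residue field $k$ of $\pi_0R$ gives an $\mathbb E_\infty$-map $\mathrm K(R)\to\tau_{\le0}\mathrm K(k)=\mathbb Z$. This induces a map $\mathrm K^{(n+1)}(R)\to\mathrm K^{(n)}(\mathbb Z)$, which proves the first claim.

For $p$ and $\ell$ as in the statement, Quillen's computation [Q1] identifies $\mathrm K(\mathbb F_\ell)^\wedge_p$ with the $\mathbb E_\infty$-ring $j_p=\tau_{\ge0}L_{K(1)}\mathbb S$. Devalapurkar and Raksit [DR, Theorem 0.1.4] construct an $S^1$-equivariant $\mathbb E_\infty$-map $j_p\to\mathrm{THH}(\mathbb Z)^\wedge_p$, with trivial action on $j_p$. Composing with $\mathrm{THH}(\mathbb Z)^\wedge_p\to H^{\otimes T^2}$ gives a map $\mathrm K(\mathbb F_\ell)\to A_{T^2}$. By iteration we obtain $\mathrm K^{(n)}(\mathbb F_\ell)\to A_{T^{n+1}}$, and Theorem C applies. ∎
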